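\documentclass[12pt]{amsart}
\usepackage{amssymb,mathrsfs}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{conj}[thm]{Conjecture}
\def\para{\refstepcounter{thm}\par\medskip\noindent\textbf{\thethm.} }
\numberwithin{equation}{thm}
\renewcommand{\theenumi}{\roman{enumi}}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\sH}{\mathscr{H}}
\newcommand{\fS}{\mathfrak{S}}
\newcommand{\frh}{\mathfrak{h}}
\newcommand{\reg}{\mathrm{reg}}
\newcommand{\ve}{\varepsilon}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\KZ}{KZ}
\newcommand{\HInd}{{}^{\sH}\!\operatorname{Ind}}
\newcommand{\HcoInd}{{}^{\sH}\!\operatorname{coInd}}
\newcommand{\HRes}{{}^{\sH}\!\operatorname{Res}}
\newcommand{\OInd}{{}^{\cO}\!\operatorname{Ind}}
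\newcommand{\ORes}{{}^{\cO}\!\operatorname{Res}}

\begin{document}

\title[Straight segments and the Mackey formulas]
{Straight segments and the Mackey formulas for Hecke algebras
and categories $\cO$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We give short proofs of the two Mackey formulas of Kuwabara, Miyachi and Wada:
\begin{enumerate}
\item the formula for Ariki--Koike algebras over any commutative ring;
\item the formula for the categories $\cO$ of rational Cherednik algebras.
\end{enumerate}
The proof of (ii) rests on the fact that the Hecke algebra of a complex
reflection group is spanned by the straight segments from an orbit to a generic
point. It uses no special coset representatives and applies to every complex
reflection group, so it also proves their conjecture.
\end{abstract}

\maketitle
\setcounter{section}{-1}

\section{Introduction}

For subgroups $A$ and $B$ of a finite group $G$, Mackey's formula \cite{Mac} reads
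\begin{equation}\label{classical}
\Res^G_A\circ\Ind^G_B\cong\bigoplus_{u\in A\backslash G/B}
\Ind^A_{A\cap uBu^{-1}}\circ\,u(-)\circ\Res^B_{u^{-1}Au\cap B},
\end{equation}
where $u(-)$ is conjugation by $u$. It expresses the partition of $G$ into
double cosets. Once the group algebra is deformed, one has to find a substitute
for this partition.

Kuwabara, Miyachi and Wada \cite{KMW} proved two deformations of
\eqref{classical} for the complex reflection group $W_{n,r}$ of type $G(r,1,n)$:
\begin{enumerate}
\item for the cyclotomic Hecke algebra and its standard parabolic subalgebras,
over any commutative ring \cite[Theorem 3.12]{KMW};
\item for the Bezrukavnikov--Etingof functors $\OInd$ and $\ORes$ between the
categories $\cO$ attached to $W_{n,r}$ and its parabolic subgroups
\cite[Theorem 5.6]{KMW}.
\end{enumerate}
They expected (ii) to hold in general.

\begin{conj}[{\cite[Conjecture 0.1]{KMW}}]\label{conj}
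The functors $\OInd$ and $\ORes$ satisfy \eqref{classical} whenever $G$ is a
finite complex reflection group and $A$, $B$ are parabolic subgroups.
\end{conj}

We reprove (i) in Theorem \ref{thm:AK}. We prove Conjecture \ref{conj}, and
with it (ii), in Theorem \ref{thm:O}.

Let us recall what else was known. For Iwahori--Hecke algebras the formula is
classical \cite[Proposition 9.1.8]{GP}. Vazirani \cite{Vaz} treated (i) for
$A=B=W_{n-1,r}$. For the categories $\cO$, the formula in Grothendieck groups is
\cite[Lemma 2.5]{SV}, and Losev and Shelley-Abrahamson \cite[Theorem 2.7.2]{LS}
obtained the isomorphism of functors for Coxeter groups.

Outside the Coxeter case, the obstacle is that there is no good theory of reduced
words. In \cite{KMW} it is overcome by constructing special double coset
representatives, checking that certain identities among them hold in the braid
group, and computing their monodromy. We use Euclidean length in place of word
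length. When a moving segment crosses a reflecting hyperplane, the Hecke relation
says that its class changes by a unit and by strictly shorter paths. It follows
that the Hecke algebra of $W$ is spanned by the $|W|$ segments from an orbit to
a generic point. Now put the endpoints near points $a$ and $b$ with stabilizers
$A$ and $B$. The segments gather into bundles, one along $[a,ub]$ for each double
coset $AuB$, and the interior points of $[a,ub]$ have stabilizer
$A\cap uBu^{-1}$. These bundles give the summands of \eqref{classical}.

The argument has two by-products. It proves the freeness conjecture of Brou\'e,
Malle and Rouquier \cite{BMR} without the classification; that conjecture had been
settled case by case, see \cite[\S2.2]{CCPP}. It also proves the parabolic freeness
conjecture of Malle and Rouquier \cite[Conjecture 2.1]{MR}, whose known cases are
listed in \cite[\S2.3]{CCPP}.

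Several ideas are borrowed. Proving surjectivity and then counting ranks is the
method of \cite[\S3]{KMW}. The passage from Hecke algebras to categories $\cO$
follows \cite{Shan}, \cite{LS} and \cite[\S4]{KMW}. Our induction on segments was
suggested by Birkhoff's curve shortening and by the Stokes filtration of an
irregular connection. Paths folded at walls occur for affine Hecke algebras in
\cite{Ram}, and Hecke algebras with formal parameters are related to the Floer
theory of cotangent fibres in \cite{HKTY}. No result of these last two papers,
or of \cite{KMW}, is used.

The plan is the following. In \S\ref{sec:seg} we show that segments span the
Hecke algebra. In \S\ref{sec:Hecke} we deduce the Mackey formula for the Hecke
algebras of all complex reflection groups. Statement (i) allows non-invertible
parameters and prescribes the representatives, so it needs its own proof. This is
given in \S\ref{sec:AK}, which is independent of the other sections. It keeps the
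representatives of \cite{KMW} and reduces the work to two lemmas. In
\S\ref{sec:O} we lift the result of \S\ref{sec:Hecke} to the categories $\cO$.

\section{The Hecke algebras of complex reflection groups}\label{sec:seg}

In this section we describe Hecke algebras by paths, and we show that every path
can be straightened.

\para
Let $W\subset GL(\frh)$ be a finite complex reflection group, and fix an invariant
Hermitian norm on $\frh$. A \emph{hyperplane of $W$} is a reflecting hyperplane,
and $\frh^{\reg}=\frh_W^{\reg}$ is the complement of their union. By Steinberg's
theorem \cite[Theorem 1.5]{St}, the stabilizer of a point is generated by the
reflections which fix it. Such stabilizers are the \emph{parabolic subgroups}.

For a hyperplane $H=\ker\alpha_H$ of $W$, let $e_H$ be the order of its pointwise
stabilizer, and let $s_H$ be the generator of this group with
$\alpha_H\circ s_H=\exp(2\pi\sqrt{-1}/e_H)\,\alpha_H$. The \emph{angle} of a path
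in $\frh\setminus H$ is the increment of $\arg\alpha_H$ along it. A segment which
avoids $H$ has angle in $(-\pi,\pi)$.

Let $\Omega$ be an open ball which has its centre on $H$ and meets no other
hyperplane. A path in $\Omega\setminus H$ is determined up to homotopy by its
endpoints and its angle. Such a path from $v$ to $s_Hv$ with angle $2\pi/e_H$
projects to a loop in $\frh^{\reg}/W$, which we call a \emph{meridian} of $H$.

\para
Let $R$ be a commutative ring. For each $H$, fix a monic polynomial
$P_H(z)=\sum_{j=0}^{e_H}c_{H,j}z^j\in R[z]$ with $c_{H,0}\in R^\times$, depending
only on the $W$-orbit of $H$. We compose paths from left to right. For
$x,y\in\frh^{\reg}$, take the free $R$-module on the homotopy classes of paths in
$\frh^{\reg}/W$ from the image of $x$ to the image of $y$. Let $\sH_W(x,y)$ be its
quotient by the span of all $\gamma P_H(\tau)\gamma'$, where $\tau$ is a meridian
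of $H$ and $\gamma,\gamma'$ are paths.

Then $\sH_W(x)=\sH_W(x,x)$ is the Hecke algebra of \cite[Definition 4.21]{BMR}.
Since paths are invertible, $\sH_W(x,y)$ is free of rank one over $\sH_W(x)$ and
over $\sH_W(y)$. A path $\gamma$ in $\frh^{\reg}$ from a point of $Wx$ to a point
of $Wy$ gives an element of $\sH_W(x,y)$, also written $\gamma$. The paths $\gamma$
and $w\gamma$ give the same element for $w\in W$. The polygonal paths from $Wx$
to $y$ span $\sH_W(x,y)$.

\begin{lem}\label{lem:cross}
Let $p,y_0\in\frh^{\reg}$, and suppose that the segment $[p,y_0]$ meets at most
one hyperplane of $W$. Let $y,y'$ be sufficiently close to $y_0$, with $[p,y]$ and
$[p,y']$ contained in $\frh^{\reg}$. Then $[p,y][y,y']$ is an $R$-linear
combination of $[p,y']$ and of polygonal paths from $Wp$ to $y'$ of length less
than $|p-y'|$.
\end{lem}

\begin{proof}
If $[p,y_0]$ meets no hyperplane, then $[p,y][y,y']$ is homotopic to $[p,y']$.
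Suppose that it meets $H$, at the point $h$. Write $e=e_H$, $s=s_H$ and
$c_j=c_{H,j}$. Take a ball $\Omega$ around $h$ meeting no other hyperplane, and
points $v,v'\in\Omega$ on $[p,y_0]$, lying before and after $h$ respectively.

For $0\le j\le e$, let $\eta_j$ be a path in $\Omega\setminus H$ from $s^jv$ to
$v'$ with angle $\pi-2\pi j/e$, and put
\[
\delta_j=[s^jp,s^jv]\,\eta_j\,[v',y_0].
\]
If $\tau$ is the meridian at $v$, then $\eta_j=\tau^{-j}\eta_0$, and so
$\delta_j=[p,v]\,\tau^{-j}\eta_0\,[v',y_0]$ in $\sH_W(p,y_0)$. The Hecke relation
gives
\begin{equation}\label{eq:cross}
\delta_0+c_{e-1}\delta_1+\dots+c_1\delta_{e-1}+c_0\delta_e=0 .
\end{equation}
For $0<j<e$ the angle of $\eta_j$ lies in $(-\pi,\pi)$, so we may take
$\eta_j=[s^jv,v']$. This segment misses $h$, so it is shorter than
$|s^jv-h|+|h-v'|=|v-v'|$. Hence $\delta_j$ is shorter than $|p-y_0|$. For $y'$
close to $y_0$, the path $\delta_j[y_0,y']$ is then shorter than $|p-y'|$.

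The segment $[p,y]$ is uniformly close to $[p,y_0]$. So $[p,y][y,y_0]$ is homotopic
to $[p,v]\,\eta\,[v',y_0]$, where $\eta\subset\Omega\setminus H$ consists of a
piece of $[p,y]$ and two very short segments. The angle of $\eta$ is an odd
multiple of $\pi$ of absolute value less than $2\pi$, so it is $\pm\pi$. Thus
$[p,y][y,y_0]$ equals $\delta_0$ or $\delta_e$, and the same holds for $y'$.
Consequently each of $[p,y][y,y']$ and $[p,y']$ equals $\delta_0[y_0,y']$ or
$\delta_e[y_0,y']$. As $c_0$ is a unit, the lemma follows from \eqref{eq:cross}.
\end{proof}

\para
Fix $x\in\frh^{\reg}$. For $p\in Wx$ and a hyperplane $H$ of $W$, consider the
real hyperplane
\[
\Sigma(p,H)=\{v\in\frh\mid \alpha_H(v)\in\RR\,\alpha_H(p)\}\supset H .
\]
If $[p,v]$ meets $H$, then $v\in\Sigma(p,H)$. For $H\ne H'$ we have $H+H'=\frh$,
so $\Sigma(p,H)\cap\Sigma(p,H')$ has real codimension two. Call a point
\emph{generic} if it lies on no $\Sigma(p,H)$.

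\begin{thm}\label{thm:seg}
If $y$ is generic, the segments $[p,y]$ with $p\in Wx$ form an $R$-basis of
$\sH_W(x,y)$.
\end{thm}

\begin{proof}
For generic $y$ and $\rho>0$, let $X(y,\rho)=\{p\in Wx\mid |p-y|<\rho\}$, and let
$F(y,\rho)$ be the span of the $[p,y]$ with $p\in X(y,\rho)$. We claim:
\begin{quote}
every polygonal path $\gamma$ in $\frh^{\reg}$ from $Wx$ to $y$ of length
$\ell<\rho$ belongs to $F(y,\rho)$.
\end{quote}
We argue by induction on $N=|X(y,\rho)|$, for all $y$ and $\rho$ at once. If $N=0$,
there is no such path.

Subdivide $\gamma$ and move its inner vertices slightly. This changes neither its
class nor the inequality $\ell<\rho$. We can arrange in this way that the inner
vertices are generic, and that $\gamma$, after its initial point, avoids the
finitely many codimension two subspaces $\Sigma(p,H)\cap\Sigma(p,H')$. Parametrize
$\gamma$ by arc length $t\in[0,\ell]$. Then $\gamma(t)$ is generic for all but
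finitely many $t$. For every $t>0$ and $p\in Wx$, the segment $[p,\gamma(t)]$ meets
at most one hyperplane.

Put $\rho_t=\rho-\ell+t$. By the triangle inequality, the sets
$X_t=X(\gamma(t),\rho_t)$ increase with $t$, so $|X_t|\le N$. Write
$F_t=F(\gamma(t),\rho_t)$ when $\gamma(t)$ is generic. For small $t>0$, the path
$\gamma|_{[0,t]}$ is a segment of length $t<\rho_t$, so it lies in $F_t$. Since
$F_\ell=F(y,\rho)$, it suffices to show that
\[
F_t\cdot\gamma|_{[t,t']}\subset F_{t'}
\qquad(0<t<t',\ \gamma(t)\text{ and }\gamma(t')\text{ generic}).
\]
By compactness we may assume that $t$ and $t'$ are both close to some $t_0>0$.

Let $p\in X_t\subset X_{t'}$ and put $\rho'=|p-\gamma(t')|<\rho_{t'}$. By
Lemma \ref{lem:cross}, $[p,\gamma(t)]\,\gamma|_{[t,t']}$ is a combination of
$[p,\gamma(t')]\in F_{t'}$ and of polygonal paths from $Wx$ to $\gamma(t')$ of
length less than $\rho'$. The set $X(\gamma(t'),\rho')$ is contained in
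$X_{t'}\setminus\{p\}$, so it has fewer than $N$ elements. By induction these paths
lie in $F(\gamma(t'),\rho')\subset F_{t'}$. This proves the claim.

Thus the $|W|$ segments span. Over the ring
$\ZZ[c_{H,0}^{\pm1},c_{H,1},\dots,c_{H,e_H-1}]$ of generic parameters, any $|W|$
elements which span the Hecke algebra form a basis
(\cite[proof of Theorem 4.24]{BMR}, \cite[Proposition 2.4]{Mar}). The theorem
follows for every $R$ by base change.
\end{proof}

\section{The Mackey formula for Hecke algebras}\label{sec:Hecke}

In this section we sort the segments of Theorem \ref{thm:seg} by double cosets.

\para
An \emph{$\sH_W$-module} is a $W$-equivariant local system $M$ of $R$-modules on
$\frh^{\reg}$ which satisfies the Hecke relations. A path from $x$ to $y$ acts as a
map $M_y\to M_x$. For any $x$, the functor $M\mapsto M_x$ is an equivalence with
the category of left $\sH_W(x)$-modules.

Let $A$ be a parabolic subgroup. Define $\sH_A$ from $\frh_A^{\reg}$, with the same
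polynomials $P_H$. An \emph{$A$-chart} is a non-empty $A$-stable convex open set
$U\subset\frh$ such that every hyperplane of $W$ meeting $U$ is a hyperplane of
$A$. For example, a small ball around a point with stabilizer $A$ is an $A$-chart.
Put $U^{\reg}=U\cap\frh^{\reg}$.

By averaging, $U$ contains a point fixed by $A$. Homotheties centred at this point
shrink any compact subset of $\frh_A^{\reg}$ into $U^{\reg}$. Hence $U^{\reg}$ is
connected, and for $x,x'\in U^{\reg}$ the module $\sH_A(x,x')$ can be defined using
only paths, homotopies and meridians in $U^{\reg}$. Reading these modulo $W$ gives
maps $\sH_A(x,x')\to\sH_W(x,x')$ compatible with composition. For a ball, this is
the parabolic homomorphism of \cite[\S2D, \S4C]{BMR}; see also \cite[\S1.2]{Shan}.

Restriction along these maps is the functor $\HRes^W_A$. Its left adjoint is given by
\[
(\HInd^W_AM)_x=\sH_W(x,x')\otimes_{\sH_A(x')}M_{x'}\qquad(x'\in U^{\reg}).
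\]
Up to isomorphism these functors do not depend on $U$. Indeed, nested charts give
the same functors, each chart contains a ball around a point with stabilizer $A$,
and the set of such points is connected.

For $u\in W$, let $u(-)$ be the push-forward along $u\colon\frh\to\frh$. It takes
$\sH_A$-modules to $\sH_{uAu^{-1}}$-modules.

\para
Let $A$ and $B$ be the stabilizers of $a$ and $b$. Let $D$ be any set of
representatives for $A\backslash W/B$, and put
\[
C_u=A\cap uBu^{-1},\qquad C'_u=u^{-1}Au\cap B,\qquad z_u(t)=(1-t)a+t\,ub .
\]
Multiplying $a$ by a suitable non-zero complex number, we may assume that no ratio
$\alpha_H(ub)/\alpha_H(a)$ of non-zero numbers is real. For $0<t<1$, a hyperplane
through $z_u(t)$ then contains both $a$ and $ub$. By Steinberg's theorem, the
stabilizer of $z_u(t)$ is $C_u$.

Take balls $\Omega_a$ and $\Omega_b$ around $a$ and $b$ which are charts for $A$ and
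$B$. Fix $0<\ve<1/2$ such that $z_u(\ve)\in\Omega_a$ and $z_u(1-\ve)\in u\Omega_b$
for all $u\in D$. Let $U_u$ be the set of points at distance less than $\kappa$
from $z_u([\ve,1-\ve])$. For small $\kappa>0$ it is a $C_u$-chart, and so are
$U_u\cap\Omega_a$ and $U_u\cap u\Omega_b$. Choose points
\[
x\in\Omega_a^{\reg},\quad y\in\Omega_b^{\reg},\quad
x_u\in(U_u\cap\Omega_a)^{\reg},\quad y_u\in(U_u\cap u\Omega_b)^{\reg},
\]
and put
\[
E_u=\sH_A(x,x_u)\otimes_{\sH_{C_u}(x_u)}\sH_{C_u}(x_u,y_u)
\otimes_{\sH_{C_u}(y_u)}\sH_B(u^{-1}y_u,y).
\]
Here $\sH_{C_u}(x_u)$ acts on the first factor through the chart $U_u\cap\Omega_a$.
The algebra $\sH_{C_u}(y_u)$ acts on the last factor through $u^{-1}$ and the
$C'_u$-chart $u^{-1}U_u\cap\Omega_b$.

Map the three factors to $\sH_W$ by the charts $\Omega_a$, $U_u$, $\Omega_b$, and
compose. This is balanced over both algebras, because their elements are
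represented by paths lying in both adjacent charts. We obtain a homomorphism of
$(\sH_A(x),\sH_B(y))$-bimodules
\[
\Psi\colon\bigoplus_{u\in D}E_u\longrightarrow\sH_W(x,y).
\]

\begin{lem}\label{lem:onto}
The map $\Psi$ is surjective.
\end{lem}

\begin{proof}
Moving $x$ in $\Omega_a^{\reg}$ or $y$ in $\Omega_b^{\reg}$ multiplies both sides
by invertible paths. So we may take $x$ and $y$ as close to $a$ and $b$ as we
like, with $y$ generic. By Theorem \ref{thm:seg}, it is enough to show that each
$[wx,y]$ is in the image.

Write $w^{-1}=gug'$ with $g\in A$, $u\in D$ and $g'\in B$. Applying $ug'$, we see
that $[wx,y]$ has the same class as
\[
\sigma(t)=(1-t)\,g^{-1}x+t\,ug'y\qquad(0\le t\le1).
\]
We have $|\sigma(t)-z_u(t)|\le\max(|x-a|,|y-b|)$. Cutting $\sigma$ at $t=\ve$ and
$t=1-\ve$ therefore gives three pieces, lying in $\Omega_a$, $U_u$ and $u\Omega_b$.
Join the cut points to $x_u$ and $y_u$ inside the connected sets
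$(U_u\cap\Omega_a)^{\reg}$ and $(U_u\cap u\Omega_b)^{\reg}$. This exhibits $\sigma$
as an element of $\Psi(E_u)$.
\end{proof}

\begin{thm}[The Mackey formula for Hecke algebras]\label{thm:Hecke}
The map $\Psi$ is an isomorphism, and
\[
\HRes^W_A\circ\HInd^W_B\cong\bigoplus_{u\in D}
\HInd^A_{C_u}\circ\,u(-)\circ\HRes^B_{C'_u}.
\]
\end{thm}

\begin{proof}
For $A=1$, Lemma \ref{lem:onto} says that $\sH_W(x,y)$ is generated by $[W:B]$
elements as a right $\sH_B(y)$-module. Applied to the parabolic subgroup $C_u$ of
$A$, this shows that the first factor of $E_u$ is generated by $[A:C_u]$ elements
over $\sH_{C_u}(x_u)$. The middle factor is free of rank one over that algebra,
and the last factor is spanned over $R$ by $|B|$ elements. So $E_u$ is spanned
over $R$ by $[A:C_u]\,|B|=|AuB|$ elements.

The source of $\Psi$ is thus spanned by $|W|$ elements. Their images span a free
module of rank $|W|$, so they form a basis of it \cite[Theorem 2.4]{Mats}. Hence
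$\Psi$ is bijective.

Let $M$ be an $\sH_B$-module, and apply $-\otimes_{\sH_B(y)}M_y$ to $\Psi$. The
target becomes the stalk at $x$ of $\HRes^W_A\HInd^W_BM$. In $E_u$, the last factor
gives $M_{u^{-1}y_u}$, which is the stalk at $y_u$ of $u(\HRes^B_{C'_u}M)$. The
middle factor replaces this by the stalk at $x_u$, and the first factor induces
from $C_u$ to $A$.
\end{proof}

Taking $A=1$ or $B=1$, we see that $\sH_W(x)$ is free on either side over each
parabolic subalgebra. This is the conjecture of \cite{MR}.

\section{The Mackey formula for cyclotomic Hecke algebras}\label{sec:AK}

In this section we prove \cite[Theorem 3.12]{KMW}. The letters $x,y,a,b$ now
denote permutations and exponents, and $[i,j]$ is an interval of integers.

\para
The elements of $W_{n,r}=\fS_n\ltimes(\ZZ/r\ZZ)^n$ are the $xt^a$, where
$x\in\fS_n$, $a\in[0,r-1]^n$ and $t^a=t_1^{a_1}\cdots t_n^{a_n}$. We have
$xt^ax^{-1}=t^{xa}$, where $(xa)_{x(i)}=a_i$. Put $s_0=t_1$ and $s_i=(i,i+1)$.

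Let $R$ be a commutative ring, $q\in R^\times$ and $Q_1,\dots,Q_r\in R$. The algebra
$\sH=\sH_{n,r}$ is generated by $T_0,\dots,T_{n-1}$, subject to the braid relations
of type $B_n$, to $\prod_i(T_0-Q_i)=0$, and to $(T_j+1)(T_j-q)=0$ for $j\ge1$. The
elements $L_i=q^{1-i}T_{i-1}\cdots T_1T_0T_1\cdots T_{i-1}$ commute with each
other. By \cite[Theorem 3.10]{AK}, the elements $T_w=T_xL^a$, for
$w=xt^a\in W_{n,r}$, form an $R$-basis of $\sH$.

For $j\ge1$ we have the Bernstein relation
\begin{equation}\label{eq:B}
T_jL^a-L^{s_ja}T_j=(q-1)L_{j+1}\frac{L^a-L^{s_ja}}{L_{j+1}-L_j},
\end{equation}
where the quotient is taken as a polynomial. The right side vanishes if
$a_j=a_{j+1}$. It is always a combination of monomials $L^b$, where $b$ agrees with
$a$ outside $\{j,j+1\}$, $b_j<\max(a_j,a_{j+1})$ and $b_{j+1}\le\max(a_j,a_{j+1})$.
Let $\sH_{<d}$ be the span of the basis elements $T_yL^b$ with $\ell(y)<d$.
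Induction on $\ell(x)$ gives
\begin{equation}\label{eq:lead}
T_xL^a\equiv L^{xa}T_x\pmod{\sH_{<\ell(x)}}.
\end{equation}

\para
For $I\subset[0,n-1]$, let $W_I$ and $\sH_I$ be generated by the $s_i$ and the
$T_i$ with $i\in I$. Let $\fS_I$ be generated by the $s_i$ with
$i\in I\setminus\{0\}$. If $l$ is the least non-negative integer outside $I$, then
$W_I=\fS_I\ltimes\langle t_1,\dots,t_l\rangle$, and $\sH_I$ has the basis
$\{T_w\mid w\in W_I\}$.

Fix $I$ and $J$, with corresponding integers $l$ and $m$. For $x\in\fS_n$, let
$E(x)$ be the set of $j\in J\setminus\{0\}$ such that $xs_jx^{-1}=s_i$ for some
$i\in I\setminus\{0\}$. Call $u=xt^a$ \emph{$(I,J)$-reduced}, or just
\emph{reduced}, if
\begin{itemize}
\item[(R1)] $x$ is the shortest element of $\fS_Ix\fS_J$;
\item[(R2)] $a$ vanishes on $Z=[1,m]\cup x^{-1}[1,l]$;
\item[(R3)] $a_j\le a_{j+1}$ for all $j\in E(x)$.
\end{itemize}
These are the representatives chosen in \cite[2.5]{KMW}.

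Assume (R1). Then $\fS_J\cap x^{-1}\fS_Ix=\fS_{E(x)}$ \cite[Theorem 2.1.12]{GP}.
For $j\in E(x)$ we have $s_{x(j)}x=xs_j$, of length $\ell(x)+1$, so
\begin{equation}\label{eq:TxTj}
T_{x(j)}T_x=T_xT_j .
\end{equation}
Moreover, $x$ is increasing on $[1,m]$ and $x^{-1}$ is increasing on $[1,l]$. If
$i\le m$ and $x(i)\le l$, then $x$ and $x^{-1}$ give increasing maps between $[1,i]$
and $[1,x(i)]$, so $x$ is the identity on $[1,i]$. Hence
$[1,m]\cap x^{-1}[1,l]$ is an interval $[1,k]$ with $k\ge0$, fixed pointwise by $x$.

For reduced $u$, put
\[
K(u)=[0,k-1]\cup\{j\in E(x)\mid a_j=a_{j+1}\}\subset J,\qquad
K'(u)=x(K(u))\subset I,
\]
with the convention $x(0)=0$.

\begin{lem}\label{lem:group}
Let $u=xt^a$ be reduced.
\begin{enumerate}
\item For $j\in K(u)$, we have $T_{x(j)}T_u=T_uT_j$ and $s_{x(j)}u=us_j$.
\item No other element of $W_IuW_J$ is reduced. Moreover,
$u^{-1}W_Iu\cap W_J=W_{K(u)}$ and $W_I\cap uW_Ju^{-1}=W_{K'(u)}$.
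\end{enumerate}
\end{lem}

\begin{proof}
(i) If $j\ge1$, then $j\in E(x)$ and $a_j=a_{j+1}$, so we can use \eqref{eq:TxTj}
and \eqref{eq:B}. If $j=0$, then $x(1)=1$, so $T_0=L_1$ commutes with $T_x$ and
with $L^a$. The same reasoning applies in the group.

(ii) Suppose that $gu=u'h$, where $u'=x't^{a'}$ is reduced, $g=yt^\beta\in W_I$ and
$h=zt^\gamma\in W_J$. Then $yx=x'z$, so $x=x'$ and $z\in\fS_{E(x)}$. Comparing
exponents gives
\[
x^{-1}\beta+a\equiv z^{-1}a'+\gamma\pmod r .
\]
The set $Z$ is stable under $z$. So $a$ and $z^{-1}a'$ vanish on $Z$, while
$x^{-1}\beta$ and $\gamma$ vanish outside $Z$. Hence $a=z^{-1}a'$ and
$\gamma=x^{-1}\beta$.

By (R3), both $a$ and $a'$ are weakly increasing on each orbit of $\fS_{E(x)}$.
Therefore $a=a'$, and $z$ is a product of $s_j$ with $j\in E(x)$ and $a_j=a_{j+1}$.
Also $\gamma$ is supported in $[1,m]\cap x^{-1}[1,l]=[1,k]$. Thus $u=u'$ and
$h\in W_{K(u)}$. Together with (i), this proves (ii).
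\end{proof}

\begin{lem}\label{lem:span}
\begin{enumerate}
\item We have $\sH=\sum_u\sH_IT_u\sH_J$, where $u$ runs over the $(I,J)$-reduced
elements.
\item If $J'\subset I$, then $\sH_I=\sum_wT_w\sH_{J'}$, where $w$ runs over the
$(\emptyset,J')$-reduced elements of $W_I$.
\end{enumerate}
\end{lem}

\begin{proof}
Order the elements $w=xt^a$ by $\ell(x)$ first, and then lexicographically by $a$.
For (i), it suffices to show that if $w$ is not reduced, then $T_w$ lies in
$N=\sum_{v<w}\sH_IT_v\sH_J$. Note that $\sH_{<\ell(x)}\subset N$. When $a_i>0$, we
write $a^-$ for $a$ with its $i$-th entry lowered by one. One of the following
cases occurs.
\begin{itemize}
\item[(a)] $\ell(s_ix)<\ell(x)$ for some $i\in I\setminus\{0\}$. Then
$T_w=T_iT_{s_iw}\in N$.
\item[(b)] $\ell(xs_j)<\ell(x)$ for some $j\in J\setminus\{0\}$. By \eqref{eq:B},
$T_w=T_{xs_j}T_jL^a$ is $T_{xs_j}L^{s_ja}T_j$ plus a combination of terms
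$T_{xs_j}L^b$. All of these lie in $N$.
\item[(c)] $a_i>0$ for some $i\le m$. Then $T_w=T_xL^{a^-}L_i\in N$.
\item[(d)] $a_i>0$ for some $i$ with $x(i)\le l$. By \eqref{eq:lead},
$L^{xa^-}T_x\in N$, and $T_w\equiv L_{x(i)}L^{xa^-}T_x$ modulo $N$. Since
$L_{x(i)}\in\sH_I$, we get $T_w\in N$.
\item[(e)] (R1) holds and $a_j>a_{j+1}$ for some $j\in E(x)$. By \eqref{eq:TxTj}
and \eqref{eq:B}, $T_{x(j)}T_w$ is $T_xL^{s_ja}T_j$ plus a combination of terms
$T_xL^b$. Here $s_ja$ and all the $b$ precede $a$. Since $T_{x(j)}$ is invertible
in $\sH_I$, we get $T_w\in N$.
\end{itemize}
For (ii), run this induction for the pair $(\emptyset,J')$, starting from
$w\in W_I$. Only (b) and (c) occur, and the smaller elements they produce stay in
$W_I$.
\end{proof}

By Lemma \ref{lem:group} (i), $T_u\sH_{K(u)}$ and $T_u\sH_J$ are left
$\sH_{K'(u)}$-modules. Put $T_u(-)=T_u\sH_{K(u)}\otimes_{\sH_{K(u)}}-$.

\begin{thm}[The Mackey formula for cyclotomic Hecke algebras]\label{thm:AK}
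The reduced elements $u$ form a set of representatives for
$W_I\backslash W_{n,r}/W_J$, and the following hold.
\begin{enumerate}
\item Multiplication is an isomorphism of $(\sH_I,\sH_J)$-bimodules
\[
\bigoplus_u\sH_I\otimes_{\sH_{K'(u)}}T_u\sH_J\longrightarrow\sH .
\]
\item For every left $\sH_J$-module $M$, there is a natural isomorphism of
$\sH_I$-modules
\[
\sH\otimes_{\sH_J}M\cong\bigoplus_u
\bigl(\sH_I\otimes_{\sH_{K'(u)}}T_u\sH_J\bigr)\otimes_{\sH_J}M .
\]
\item There is an isomorphism of functors
\[
\Res^{\sH}_{\sH_I}\circ\Ind^{\sH}_{\sH_J}\cong\bigoplus_u
\Ind^{\sH_I}_{\sH_{K'(u)}}\circ\,T_u(-)\circ\Res^{\sH_J}_{\sH_{K(u)}}.
\]
\end{enumerate}
\end{thm}

\begin{proof}
We may assume $R\ne0$. By Lemma \ref{lem:span} (ii), the summand for $u$ in (i) is
spanned by the elements $T_{w_1}\otimes T_uT_{w_2}$, where $w_1\in W_I$ is
$(\emptyset,K'(u))$-reduced and $w_2\in W_J$. By Lemma \ref{lem:group} (ii), there
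are at most $[W_I:W_{K'(u)}]\,|W_J|=|W_IuW_J|$ of them, and the double cosets
$W_IuW_J$ are disjoint. So there are at most $|W_{n,r}|$ such elements in all.

Their images span $\sH$ by Lemma \ref{lem:span} (i), and $\sH$ is free of rank
$|W_{n,r}|$. Hence every double coset occurs, and the products $T_{w_1}T_uT_{w_2}$
form a basis of $\sH$. This proves (i), and (ii) follows.

Taking $w_1=1$, we see that $T_u\sH_J$ is free over $\sH_J$ on the generator $T_u$.
Thus $T_u\sH_J\cong T_u\sH_{K(u)}\otimes_{\sH_{K(u)}}\sH_J$, and (iii) follows
from (ii).
\end{proof}

\section{The Mackey formula for the categories $\cO$ of rational Cherednik algebras}
\label{sec:O}

In this section we return to the setting of \S\ref{sec:Hecke}, with $R=\C$, and
prove Conjecture \ref{conj}.

\para
Fix a conjugation-invariant complex function $c$ on the reflections of $W$. For a
parabolic subgroup $A$, let $\cO(A)$ be the category $\cO$ of the rational
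Cherednik algebra $H_c(A,\frh)$ at $t=1$ \cite{GGOR}. Replacing $\frh$ by
$\frh/\frh^A$ gives an equivalent category \cite[\S2.3]{BE}, compatibly with the
functors below. Conjugation by $u\in W$ gives an equivalence
$u(-)\colon\cO(A)\to\cO(uAu^{-1})$.

For $M\in\cO(A)$, let $\KZ_A(M)$ be the $A$-equivariant local system of horizontal
sections of $M$ on $\frh_A^{\reg}$. It is an $\sH_A$-module, for polynomials $P_H$
which depend only on the values of $c$ on the reflections fixing $H$
\cite[Theorem 5.13]{GGOR}. We use three published facts, valid for every complex
reflection group $W$ and parabolic subgroup $A$. The hypothesis
$\dim\sH_W(x)=|W|$ in the sources holds by Theorem \ref{thm:seg}.
\begin{itemize}
\item[(O1)] The category $\cO(W)$ has enough projectives, and $\KZ_W$ is fully
faithful on them. The functor $\KZ_W(-)_x$ is represented by a projective object
$P$ with $\End(P)^{\mathrm{opp}}\cong\sH_W(x)$
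\cite[\S5.4, Theorems 5.15 and 5.16]{GGOR}.
\item[(O2)] The functors $\ORes^W_A$ and $\OInd^W_A$ are exact and biadjoint
(\cite[Proposition 3.9, Theorem 3.10]{BE}, \cite{Los}). Hence both preserve
projectives.
\item[(O3)] We have $\KZ_A\circ\,\ORes^W_A\cong\HRes^W_A\circ\KZ_W$
\cite[Theorem 2.1]{Shan}.
\end{itemize}
Let $\HcoInd^W_A$ be the right adjoint of $\HRes^W_A$.

\begin{lem}\label{lem:KZ}
\begin{enumerate}
\item We have $\KZ_{uAu^{-1}}\circ\,u(-)\cong u(-)\circ\KZ_A$.
\item On projective objects, we have
$\KZ_W\circ\,\OInd^W_A\cong\HcoInd^W_A\circ\KZ_A$.
\end{enumerate}
\end{lem}

\begin{proof}
(i) The linear map $u$ carries the Dunkl operators of $A$ to those of $uAu^{-1}$.
So it carries the connection of $M$ to that of $u(M)$.

(ii) This is the argument of \cite[\S2]{Shan}. For projective objects
$P\in\cO(W)$ and $Q\in\cO(A)$, the three facts give natural isomorphisms
\begin{align*}
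\Hom(P,\OInd^W_AQ)&\cong\Hom(\ORes^W_AP,Q)
\cong\Hom(\HRes^W_A\KZ_WP,\KZ_AQ)\\
&\cong\Hom(\KZ_WP,\HcoInd^W_A\KZ_AQ).
\end{align*}
Take $P$ as in (O1), so that $(\KZ_WP)_x$ is the regular module. The two ends are
then the stalks at $x$ of the two sides of (ii). By naturality in $P$, the
isomorphism is $\sH_W(x)$-linear.
\end{proof}

\begin{thm}[The Mackey formula for $\cO$]\label{thm:O}
Let $W$ be a finite complex reflection group, let $A$ and $B$ be parabolic
subgroups, and let $D$ be any set of representatives for $A\backslash W/B$. For
every parameter $c$, there is an isomorphism of functors
\[
\ORes^W_A\circ\OInd^W_B\cong\bigoplus_{u\in D}
\OInd^A_{A\cap uBu^{-1}}\circ\,u(-)\circ\ORes^B_{u^{-1}Au\cap B}.
\]
\end{thm}

\begin{proof}
Apply Theorem \ref{thm:Hecke} to the pair $(B,A)$ with the representatives
$u^{-1}$, and take right adjoints. This gives
\[
\HRes^W_A\circ\HcoInd^W_B\cong\bigoplus_{u\in D}
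\HcoInd^A_{C_u}\circ\,u(-)\circ\HRes^B_{C'_u}.
\]
Let $\Phi$ and $\Phi'$ be the two sides of the formula to be proved. All the
functors occurring in them are exact and preserve projectives. By (O3),
Lemma \ref{lem:KZ} and the last display, $\KZ_A\circ\,\Phi$ and
$\KZ_A\circ\,\Phi'$ are isomorphic on the projective objects of $\cO(B)$. Since
$\KZ_A$ is fully faithful on projectives, $\Phi$ and $\Phi'$ are isomorphic on
these objects. Both functors are right exact, so the isomorphism extends to all of
$\cO(B)$ by taking projective presentations.
\end{proof}

\end{document}
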